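\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\bigo}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\HamPM}{\textsc{HamPM}}

\title{\bf Hamming distance complete pattern matching\\ in $n\,m^{0.499}$ time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Graf, Labib and Uzna\'nski proved that pattern matching under a piecewise polynomial score either takes near-linear time or is equivalent to computing text-to-pattern Hamming distances. For a text of length $n$ and a pattern of length $m$, the best running time in the second case has stayed at $n\sqrt m$, up to logarithmic factors, since the work of Abrahamson (SICOMP'87).

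We compute all text-to-pattern Hamming distances exactly and deterministically in $\bigo(nm^{0.499})$ time. Up to polylogarithmic factors, the same bound holds for dominance, threshold, $\ell_{2p+1}$ distances and every other piecewise polynomial score, even of polylogarithmic degree and with curved boundaries. We also improve the known tradeoffs for bounded alphabets, sparse inputs and $k$ mismatches by a power of $m$, wherever they exceed linear time by a power of $m$.
\end{abstract}

\section{Introduction}

Many ways of comparing a pattern $\mathbf P$ of length $m$ with a text $\mathbf T$ of length $n\ge m$ have the same algebraic form. One fixes a score function $\diamond$ and asks for
\[
\mathbf O[i]=\sum_{j=0}^{m-1}\mathbf P[j]\diamond\mathbf T[i+j],\qquad 0\le i\le n-m.
\]
We call this $(+,\diamond)$ pattern matching. The score $\mathbf 1[x\ne y]$ gives the text-to-pattern Hamming distance problem, \HamPM. Other familiar scores are dominance $\mathbf 1[x\le y]$, threshold $\mathbf 1[|x-y|\ge\delta]$ and the $\ell_1$ distance $|x-y|$.

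The main theorem of Graf, Labib and Uzna\'nski~\cite{GLU} classifies the scores that are piecewise polynomial, of constant degree, with pieces cut out by lines. Axis-orthogonal scores take $\tO(n)$ time. All others are equivalent to \HamPM{} up to polylogarithmic factors, and so take $\tO(n\sqrt m)$ time. This bound balances two methods: a Fourier transform for each frequent symbol, and enumeration of matching pairs for each rare one. With $\sqrt m$ equally frequent symbols, both methods cost $n\sqrt m$. The equivalence was presented in~\cite{GLU} as evidence of a barrier common to the whole class. Is $n\sqrt m$ the true complexity of this class?

\subsection*{Our contribution:}
It is not. We solve \HamPM{} in deterministic $\bigo(nm^{0.499})$ time, and every problem of the class in $\tO(nm^{0.499})$ time (Theorem~\ref{th:main}). This upper bound needs neither constant degree nor linear boundaries.

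The saving is made on the frequent symbols. We add up many convolutions of sparse vectors in less time than it would take to write down their Fourier transforms. Each batch of transforms splits into a sparse part and a part lying in a small fixed subspace. The sparse part is handled entry by entry. For the other part, we superimpose many batches in one array so that all unwanted products vanish.

No fast matrix multiplication routine is used. The hidden constants are very large, and the result is purely asymptotic.

\subsection*{Further applications:}
The method gives a saving at every polynomial sparsity, so it also improves the tradeoffs in Table~\ref{tab:results}. These are derived in Section~\ref{sec:concl}.

\begin{table}[t]
\centering\small
\begin{tabular}{lll}
\toprule
Problem & Previous bound & This paper\\
\midrule
Hamming & $\bigo(n\sqrt m)$, Las Vegas \cite{CJVX} & $\bigo(nm^{0.499})$\\
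Dominance, threshold & $\bigo(n\sqrt m)$, Las Vegas \cite{CJVX} & $\tO(nm^{0.499})$\\
$\ell_{2p+1}$, piecewise polynomials & $\tO(n\sqrt m)$ \cite{GLU} & $\tO(nm^{0.499})$\\
Hamming, alphabet size $\sigma$ & $\tO(n\sigma)$ \cite{FP} & $\tO(nm^\gamma+m^{-\varepsilon}n\sigma)$\\
$s_t$ and $s_p$ relevant entries & $\tO(n+\sqrt{ns_ts_p})$ \cite{GLU} & $\tO(nm^\gamma+m^{-\varepsilon}\sqrt{ns_ts_p})$\\
$k$ mismatches & $\bigo(n+nk/\sqrt m)$, Monte Carlo \cite{CJVX} & $\tO(nm^\gamma+nk/m^{1/2+\varepsilon})$\\
\bottomrule
\end{tabular}
\caption{Old and new bounds. Here $\gamma>0$ is arbitrary and $\varepsilon>0$ depends only on $\gamma$.}
\label{tab:results}
\end{table}

\section{Related work}

\textbf{Exact pattern matching.} Fischer and Paterson~\cite{FP} solved \HamPM{} with one convolution per symbol. Abrahamson~\cite{Abr} and, independently, Kosaraju obtained $\bigo(n\sqrt{m\log m})$ time for any alphabet. Chan, Jin, Vassilevska Williams and Xu~\cite{CJVX} reached $\bigo(n\sqrt m)$ with a Las Vegas algorithm, and Jin and Xu~\cite{JX} reached $\bigo(n\sqrt{m\log\log m})$ deterministically. We know of no earlier improvement of the exponent. By a reduction attributed to Indyk (see~\cite{CJVX,GU}), any such improvement yields subcubic Boolean matrix multiplication, so it is expected to be algebraic, as ours is.

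\textbf{Neighboring problems.} Approximate Hamming distances have recently become much faster~\cite{FKN,UznA}. We take the name \emph{colored convolution} from~\cite{UznA}. Alman and Vassilevska Williams~\cite{AV} obtained truly subquadratic 3SUM by computing selected entries of a thin matrix product in less time than the size of the product. Our aim for Fourier transforms is analogous, but we do not use their theorem.

\textbf{Matrix rigidity.} Alman and Williams~\cite{AW} wrote the Walsh--Hadamard matrix as a sparse matrix plus one of low rank, by interpolating parity on an interval around its typical argument. Dvir and Liu~\cite{DL} found such decompositions for Fourier and circulant matrices, and Alman~\cite{Alm} and Kivva~\cite{Kiv} for Kronecker products. Sinai~\cite{Sin} combines the Chinese remainder theorem with the fact that a Fourier matrix has few eigenvalues to construct low-rank approximations. Lemma~\ref{lem:split} applies the interpolation of~\cite{AW} to eigenvalues.

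\textbf{Superimposed products.} Fitting inner products into the unused dimensions of a bilinear algorithm is an idea of Sch\"onhage~\cite{Sch}. Discarding conflicting blocks after a random choice is familiar from the laser method~\cite{CW}, and repairing the resulting holes with several copies from~\cite{DWZ}. Lemmas~\ref{lem:codes} and~\ref{lem:pack} draw on these ideas.

\section{Preliminaries}

We use a word RAM with $\Theta(\log n)$-bit words, and $\tO$ hides factors polylogarithmic in $n$. We write $*$ for convolution and $\odot$ for the entrywise product. A matrix is \emph{monomial} if it has exactly one nonzero entry in each row and column. As in~\cite{GLU}, strings may contain ``ignore'' marks $\star$, which contribute nothing to any score. The other entries are \emph{relevant}.

\begin{definition}
A \emph{colored convolution} of length $m$ with $\sigma$ colors is the task of computing $\sum_{c=1}^{\sigma}x_c*y_c$, where the vectors $x_c,y_c\in\Z^m$ are given by lists of their nonzero entries. We denote the total numbers of nonzero entries on the two sides by $s_x$ and $s_y$, and put $s=s_x+s_y$. We assume that $m,\sigma\le\poly(n)$ and that entries have $\poly\log n$ bits.
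\end{definition}

Our arrays are elements of tensor products of $\bigo(\log m)$ spaces of constant dimension, called \emph{axes}. Applying a square matrix or a linear functional along one axis takes a linear number of operations. Doing so along all axes in turn therefore takes near-linear time (Yates's algorithm).

We need one tail bound.

\begin{lemma}[Serfling~\cite{Ser}]\label{lem:serfling}
Draw $v$ elements without replacement from a list of $V$ numbers in $[-1,1]$. For $\delta>0$, the probability that the sample mean is at least $\delta$ below the mean of the list is at most
\[
\exp\Big(-\frac{v\delta^2}{2(1-(v-1)/V)}\Big).
\]
\end{lemma}

\section{Main results}

\emph{Remark:} Input symbols and coefficients of scores are integers of absolute value at most $\poly(n)$.

\begin{definition}\label{def:score}
A \emph{piecewise polynomial} is a function $x\diamond y=\sum_i P_i(x,y)\cdot\mathbf 1[Q_i(x,y)>0]$ with $\poly\log n$ summands, where the $P_i$ and $Q_i$ are integer polynomials of degree $\poly\log n$.
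\end{definition}

The class of~\cite{GLU} is the case where the $P_i$ have constant degree and the $Q_i$ are linear.

\begin{theorem}\label{th:main}
\HamPM{} can be solved deterministically in $\bigo(nm^{0.499})$ time. For every piecewise polynomial $\diamond$, $(+,\diamond)$ pattern matching can be solved deterministically in $\tO(nm^{0.499})$ time, even with ignore marks.
\end{theorem}

This covers the entire Hamming distance complete side of the pattern matching dichotomy of~\cite{GLU}. In Section~\ref{sec:pm} we derive it from the following theorem, which is proved in Section~\ref{sec:cc}. For comparison, one Fourier transform per color takes $\tO(\sigma m)$ time.

\begin{theorem}\label{th:colored}
Colored convolution can be solved deterministically within each of these bounds:
\begin{enumerate}
\item[(i)] $\tO(\sigma m^{0.99797}+sm^{0.4981}+m^{1.497})$;
\item[(ii)] $\tO(\sigma m^{1-\varepsilon}+(s+m)m^{\gamma})$, for every fixed $\gamma>0$ and some $\varepsilon=\varepsilon(\gamma)>0$.
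\end{enumerate}
\end{theorem}

\section{Warm-up}\label{sec:warm}

We first consider two colors and a transform of prime length $p$. Let $\F$ be a field of odd characteristic with a primitive $p$-th root of unity $\zeta$, and let $F_p=(\zeta^{ij})_{i,j\in\Z_p}$. This matrix is symmetric and invertible. Its square is monomial, being $p$ times the matrix of the permutation $i\mapsto-i$. We store two vectors of length $p$ as one element of
\[
V_p=\F^p\oplus\F^p=\F^{\{0,1\}\times\Z_p}.
\]

\paragraph{Involution:} For either choice of $G\in\{F_p,F_p^{-1}\}$, transforming both vectors factors as
\begin{equation}\label{eq:factor}
\begin{pmatrix}F_p&0\\0&F_p\end{pmatrix}
=\underbrace{\begin{pmatrix}0&G^{-1}\\G&0\end{pmatrix}}_{H_p}\,
\underbrace{\begin{pmatrix}0&G^{-1}F_p\\GF_p&0\end{pmatrix}}_{R_p}.
\end{equation}
The nonzero blocks of $R_p$ are $I$ and $F_p^2$, so $R_p$ is monomial. Also $H_p^2=I$. We use $G=F_p$ on the $x$-side and $G=F_p^{-1}$ on the $y$-side.

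\paragraph{Signs:} Let $\be_j$ be the $j$-th unit vector. For $a\in\{\pm1\}$ and $j\in\Z_p$, put
\[
\bu_{a,j}=(\be_j,\ aF_p\be_j),\qquad \bv_{a,j}=(\be_j,\ aF_p^{-1}\be_j).
\]
Each family is a basis of $V_p$. We call them the \emph{sign bases} of the $x$-side and the $y$-side. On either side, $H_p$ multiplies a basis vector by its sign $a$.

\paragraph{Orthogonality:} For $\eta\in\{\pm1\}$, define the functional $\chi_\eta(z)=\frac12\sum_i(z[0,i]+\eta z[1,i])$ on $V_p$. Since $F_p^{T}F_p^{-1}=I$, we have
\begin{equation}\label{eq:orth}
\chi_\eta(\bu_{a,j}\odot\bv_{a',j'})=\frac{1+\eta aa'}{2}\cdot\mathbf 1[j=j'].
\end{equation}
So after an entrywise multiplication, one linear functional can still test whether two basis vectors match.

On a product of many such axes, the involution multiplies a basis vector by the product of its signs. A polynomial of low degree computes this product whenever the signs are roughly balanced, and low degree translates into sparsity. What is left has a surplus of one sign. By~\eqref{eq:orth}, this surplus can keep superimposed computations apart.

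\section{Colored convolution}\label{sec:cc}

This section proves Theorem~\ref{th:colored}. We assume that $m$ is larger than a suitable constant.

\paragraph{Parameters:} Fix an integer $B\ge2$ and rationals $0<w<\tau\le\frac12$ and $0<\varphi\le\frac12$. Put
\[
\nu=\frac{(1+\tau)/2-w}{1-w}>\frac12,\qquad g_0=\frac{\varphi\tau^2}{2(1+\varphi)},
\]
and fix a constant $g$ with
\begin{equation}\label{eq:g}
0<g<\min\{g_0,\ w\ln(2\nu)\}.
\end{equation}
Let $h$ be the number of primes up to $B$, and let $b$ be their product. All of these are constants.

Let $r$ be the least positive integer such that $(b/2)^r\ge m$ and both $wr$ and $\varphi r/2$ are integers. Put $K=hr$ and $N=b^r$. Then $K=\Theta(\log m)$ and $N=\Theta(2^rm)$. Let $p_1\le\dots\le p_K$ list every prime up to $B$ exactly $r$ times. Finally, put
\[
D=\sum_{J\subseteq[K],\ |J|\le\tau K}\ \prod_{\ell\in J}(p_\ell+1),\qquad E=\big(\sqrt B/\nu\big)^{wK}.
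\]

\begin{theorem}\label{th:param}
Colored convolution can be solved deterministically in time
\begin{equation}\label{eq:time}
\tO\Big(\sigma Ne^{-gK}+sE(D+E)+e^{gK}(2^KN)^{1+\varphi}+2^{9K}\Big).
\end{equation}
\end{theorem}

We first restate the problem as a sum of entrywise products. We then split the transform (Lemma~\ref{lem:split}), compute its dense part (Lemma~\ref{lem:biased}), and multiply the dense parts (Lemmas~\ref{lem:codes} and~\ref{lem:pack}).

\paragraph{The field:} The outputs have $\poly\log n$ bits. By the Chinese remainder theorem, it suffices to find them modulo $\poly\log n$ primes $q>K$ with $q\equiv1\pmod b$. As $b$ is constant, the prime number theorem for arithmetic progressions supplies enough such primes of magnitude $\poly\log n$. We find them, and the required roots of unity, by exhaustive search. From now on we work over one field $\F=\F_q$.

\paragraph{The group:} Write each position in $[0,m)$ with $r$ digits in base $b/2$, and view the digits as an element of $\Z_b^r\cong\prod_{\ell}\Z_{p_\ell}$. Adding two such elements causes no wraparound. Hence we may convolve over this group and afterwards add the entry at $(d_0,\dots,d_{r-1})$ to position $\sum_i d_i(b/2)^i$. On this group, the matrix $F=\bigotimes_\ell F_{p_\ell}$ satisfies $F(x*y)=Fx\odot Fy$.

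\paragraph{Batches:} Divide the colors into $\lceil\sigma/2^K\rceil$ batches of $2^K$, padding the last with zero vectors. Name the colors in a batch by strings $e\in\{0,1\}^K$, and attach bit $e_\ell$ to axis $\ell$. Batch $t$ becomes a pair of vectors
\[
X_t,Y_t\in\cV=\bigotimes_{\ell=1}^K V_{p_\ell},\qquad\dim\cV=2^KN.
\]
The matrix $\Phi=\bigotimes_\ell\mathrm{diag}(F_{p_\ell},F_{p_\ell})$ applies $F$ to every color of a batch. It suffices to compute
\begin{equation}\label{eq:goal}
\sum_t\Phi X_t\odot\Phi Y_t.
\end{equation}
Summing this array over $e$ and applying $F^{-1}$ gives the answer in $\tO(2^KN)$ further time.

Tensor products of sign bases give sign bases $\bu_{a,j}$ and $\bv_{a,j}$ of $\cV$, now indexed by $a\in\{\pm1\}^K$ and $j\in\prod_\ell\Z_{p_\ell}$. Call $a$ \emph{positive} if $\sum_\ell a_\ell>\tau K$, \emph{negative} if $\sum_\ell a_\ell<-\tau K$, and \emph{biased} in either case. The word \emph{entry} and the product $\odot$ always refer to the standard basis. Coefficients in a sign basis are called \emph{sign coordinates}.

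\begin{lemma}\label{lem:split}
There is a decomposition $\Phi=S+L$ with the following properties.
\begin{itemize}
\item Each column of $S$ has at most $D$ nonzero entries, which can be listed in $\tO(D)$ time.
\item $L=MR$, where $R=\bigotimes_\ell R_{p_\ell}$ is monomial and $M\bu_{a,j}=\mu_a\bu_{a,j}$. The scalar $\mu_a$ is computable in $\tO(1)$ time and is zero unless $a$ is biased.
\end{itemize}
The same holds on the $y$-side, for the basis $\bv_{a,j}$. We write that decomposition as $\Phi=S'+L'$.
\end{lemma}

\begin{proof}
By~\eqref{eq:factor}, $\Phi=HR$ with $H=\bigotimes_\ell H_{p_\ell}$. If $d(a)$ is the number of minus signs in $a$, then $H\bu_{a,j}=(-1)^{d(a)}\bu_{a,j}$. For unbiased $a$, the number $d(a)$ lies in an interval of length $\tau K$. Since $q>K$, there is a polynomial over $\F$,
\[
\psi(d)=\sum_{0\le i\le\tau K}\psi_i\binom di,
\]
that equals $(-1)^d$ on the integers of this interval.

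Let $\Pi_\ell$ apply $(I-H_{p_\ell})/2$ along axis $\ell$. It fixes $\bu_{a,j}$ if $a_\ell=-1$ and sends it to zero otherwise. Therefore
\[
\Psi=\sum_{|J|\le\tau K}\psi_{|J|}\prod_{\ell\in J}\Pi_\ell
\]
multiplies $\bu_{a,j}$ by $\psi(d(a))$. Take $S=\Psi R$ and $M=H-\Psi$, so that $\mu_a=(-1)^{d(a)}-\psi(d(a))$. A column of $(I-H_p)/2$ has $p+1$ nonzero entries. Expanding the formula for $\Psi$ thus gives each column of $S$ as a sum of at most $D$ explicit multiples of unit vectors. The proof applies to both choices of $G$.
\end{proof}

We cannot afford to write out all entries of the vectors $LX_t$. The next lemma gives the two kinds of access that we need instead.

\begin{lemma}\label{lem:biased}
In total time $\tO((\sigma+2^K)Ne^{-gK}+sE^2+2^{3K})$ we can list the nonzero sign coordinates of all $LX_t$ and $L'Y_t$, and build a structure that returns any entry of any of these vectors in $\tO(E)$ time.
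\end{lemma}

\begin{proof}
We describe the $x$-side; the $y$-side is the same. A biased $a$ has more than $(1+\tau)K/2$ equal signs. So it is constant on a uniformly random set $U\subseteq[K]$ of size $wK$ with probability at least
\[
\prod_{i=0}^{wK-1}\frac{(1+\tau)K/2-i}{K-i}\ge\nu^{wK}.
\]
Greedy covering therefore finds $\bigo(K\nu^{-wK})$ sets $U$ such that every biased $a$ is constant on one of them. This takes $\tO(2^{3K})$ time. Assign each biased $a$ to one \emph{class} $(U,\alpha)$ such that $a$ equals $\alpha$ throughout $U$. Then $LX_t$ is the sum, over classes, of its parts with sign vectors in that class.

Fix a class $(U,\alpha)$ and a batch $t$, and let $Z$ be the corresponding part. Take each nonzero entry of $RX_t$, change to the sign basis on the axes in $U$, and generate only the coordinates that have sign $\alpha$ on all these axes. There are at most $B^{wK}$ of them. Accumulate the results in an array of size $2^{K-wK}N$. In this array, change to the sign basis on the remaining axes. Multiply each coordinate by $\mu_a$ if its sign vector $a$ is in the class, and by zero otherwise. We now have the sign coordinates of $Z$.

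Next, change back to the standard basis outside $U$. On each axis in $U$, the basis vectors have the form $(\be_j,\alpha G\be_j)$. The array is therefore exactly the slice of $Z$ in which $e_\ell=0$ for all $\ell\in U$. Changing one such bit from $0$ to $1$ applies $\alpha G$ along its axis, and changing it back applies $\alpha G^{-1}$. We store the slice with all these bits $0$, and also compute and store the slice with all of them $1$. Every other slice differs from one of these two in at most $wK/2$ bits. Hence every entry of $Z$ is an explicit linear combination of at most $B^{wK/2}$ stored numbers.

Summing over classes, a query takes $\tO(\nu^{-wK}B^{wK/2})=\tO(E)$ time. The work on nonzero entries is $\tO(s\nu^{-wK}B^{wK})\le\tO(sE^2)$. The work on arrays is $\tO((\sigma+2^K)N(2\nu)^{-wK})$, and $(2\nu)^{-wK}\le e^{-gK}$ by~\eqref{eq:g}.
\end{proof}

\paragraph{Layouts and codes:} To multiply the dense parts we add spare axes. Let $\mathcal A$ be a set of $(1+\varphi)K$ axes, with $(1+\varphi)r$ for each prime, ordered by prime. Let $\cW$ be the tensor product of the corresponding spaces $V_p$, so $\dim\cW=(2^KN)^{1+\varphi}$.

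A \emph{layout} is a set $C\subseteq\mathcal A$ with exactly $\varphi r$ axes of each prime. The axes outside $C$, in order, are identified with those of $\cV$. Put $\Gamma=\lceil e^{gK}\rceil$, and note that $\Gamma\le2^{K/2}$. A \emph{code} is a sequence $C_1,\dots,C_\Gamma$ of layouts.

Call $\vartheta\in\{\pm1\}^{\varphi K}$ \emph{balanced} if its sum is zero. Given $i\le\Gamma$, a balanced $\vartheta$ and a positive $a$, write $\vartheta$ on the axes of $C_i$ and $a$ on the other axes. We say that $(i,\vartheta,a)$ is \emph{safe} for the code if the resulting signs have a strictly positive sum on $C_{i'}$ for every $i'\ne i$.

A \emph{task} is a tuple $(i,\vartheta,a,a')$ with $\vartheta$ balanced and $a,a'$ positive. A code \emph{serves} the task if both $(i,\vartheta,a)$ and $(i,-\vartheta,a')$ are safe for it.

\begin{lemma}\label{lem:codes}
In $\tO(2^{9K})$ time we can construct $\bigo(1)$ codes, with tables of their safe triples, such that every task is served by at least one of them.
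\end{lemma}

\begin{proof}
Fix signs on $\mathcal A$ whose sum exceeds $\tau K$. Their mean exceeds $\tau/(1+\varphi)$. By Lemma~\ref{lem:serfling}, a uniformly random set of $\varphi K$ axes has a nonpositive sum with probability at most
\[
\exp\Big(-\frac{\varphi K\tau^2}{(1+\varphi)^2}\cdot\frac{(1+\varphi)K}{2(K+1)}\Big)\le e^{-g_0(K-1)}.
\]
The probability that this set contains $c_p$ axes of each prime $p$ is proportional to $\prod_p\binom{(1+\varphi)r}{c_p}$. By log-concavity of binomial coefficients, it is largest when all $c_p$ equal $\varphi r$. There are at most $(K+1)^h$ vectors $(c_p)$, so the set is a layout with probability at least $(K+1)^{-h}$. Consequently, a uniformly random layout has a nonpositive sum with probability at most $(K+1)^he^{-g_0(K-1)}$.

Let $\mathcal T$ be the set of tasks not yet served. Choose $C_1,\dots,C_\Gamma$ uniformly and independently. A \emph{conflict} is a task $(i,\vartheta,a,a')\in\mathcal T$ together with an index $i'\ne i$ at which one of its two safety conditions fails. Once $C_i$ is fixed, both sign strings are fixed and have sum above $\tau K$, while $C_{i'}$ is still uniform. As $g<g_0$, the expected number of conflicts is at most
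\[
2\Gamma(K+1)^he^{-g_0(K-1)}\,|\mathcal T|=2^{-\Omega(K)}|\mathcal T|.
\]
Fix the layouts one at a time, always minimizing the conditional expectation. The resulting code leaves at most a $2^{-\Omega(K)}$ fraction of $\mathcal T$ unserved. Initially there are at most $\Gamma2^{\varphi K}4^K\le2^{3K}$ tasks, so $\bigo(1)$ repetitions serve them all.

Each of the $\Gamma$ steps tries at most $2^{3K/2}$ layouts. Each trial considers at most $2^{3K}\Gamma$ possible conflicts, and finds the probability of each by enumerating at most $2^{3K}$ pairs $(C_i,C_{i'})$. The total, including the tables, is $\tO(\Gamma^22^{15K/2})\le\tO(2^{9K})$.
\end{proof}

\begin{lemma}\label{lem:pack}
Suppose that for each batch $t$ we are given vectors $Z_t,Z'_t\in\cV$ as lists of sign coordinates, in the bases $\bu$ and $\bv$ respectively, and that only biased sign vectors occur. Then $\sum_tZ_t\odot Z'_t$ can be computed in time near-linear in the total length of the lists, plus
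\[
\tO\big(\sigma Ne^{-gK}+e^{gK}(2^KN)^{1+\varphi}+2^{9K}\big).
\]
\end{lemma}

\begin{proof}
Split all vectors into their positive and negative parts, and treat the four combinations separately. For one combination, rename the signs by multiplying them by $\alpha\in\{\pm1\}$ on the $x$-side and by $\alpha'\in\{\pm1\}$ on the $y$-side, so that all occurring sign vectors become positive. We use this renaming on all axes of $\cW$ too. Let $\chi=\chi_{-\alpha\alpha'}$. On a single axis, \eqref{eq:orth} now reads
\begin{equation}\label{eq:opposite}
\chi(\bu_{a,j}\odot\bv_{a',j'})=\mathbf 1[a'=-a\text{ and }j'=j].
\end{equation}

A \emph{tag} is a pair $(\vartheta,j)$, where $\vartheta$ is balanced and $j\in\prod_{p\le B}\Z_p^{\varphi r}$. The number of tags is
\[
\binom{\varphi K}{\varphi K/2}N^\varphi\ge\frac{(2^KN)^\varphi}{K+1}.
\]
Divide the batches into as few \emph{rounds} as possible, giving the batches of one round distinct labels $(i,\vartheta,j)$, where $i\le\Gamma$ and $(\vartheta,j)$ is a tag.

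\emph{One code.} Fix a code. Assume for now that, for each batch $t$ with label $(i,\vartheta,j)$, the triple $(i,\vartheta,a)$ is safe for all $a$ occurring in $Z_t$, and $(i,-\vartheta,a')$ is safe for all $a'$ occurring in $Z'_t$. Write $Z\otimes_C z\in\cW$ for the tensor product with $z$ on the axes of $C$ and $Z$ on the others. For each round, form the following sums over its batches:
\[
\mathbf X=\sum_tZ_t\otimes_{C_i}\bu_{\vartheta,j},\qquad
\mathbf Y=\sum_tZ'_t\otimes_{C_i}\bv_{-\vartheta,j},
\]
where $(i,\vartheta,j)$ is the label of $t$. Let $\Lambda_i:\cW\to\cV$ apply $\chi$ along every axis of $C_i$. We claim that
\begin{equation}\label{eq:decode}
\Lambda_i(\mathbf X\odot\mathbf Y)=\sum_{t\text{ in the round with index }i}Z_t\odot Z'_t.
\end{equation}

To see this, expand every summand of $\mathbf X$ and $\mathbf Y$ in the sign bases, and take one term from each side. Their entrywise product factors over the axes. By~\eqref{eq:opposite}, $\Lambda_i$ sends it to zero unless the two terms have opposite signs and equal indices throughout $C_i$. In that case their sign sums on $C_i$ add up to zero. But a term has sign sum zero on $C_i$ if its batch has index $i$, and by safety it has a strictly positive sum otherwise. So both terms come from batches with index $i$. On $C_i$ they carry their tags, which must then agree, so they come from the same batch. Conversely, for two terms of the same batch with index $i$, every axis of $C_i$ contributes the factor $1$. This proves~\eqref{eq:decode}.

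In each round we write $\mathbf X$ and $\mathbf Y$ in the sign bases, change to the standard basis, and add $\mathbf X\odot\mathbf Y$ to a running total. Apart from reading the lists, this takes $\tO(\dim\cW)$ time per round, and so
\[
\tO\Big(\Big(1+\frac{\sigma/2^K}{\Gamma(2^KN)^\varphi}\Big)(2^KN)^{1+\varphi}\Big)=\tO\Big(\frac{\sigma N}{\Gamma}+\dim\cW\Big)
\]
time over all rounds. Only after the last round do we apply $\sum_i\Lambda_i$, at a cost of $\tO(\Gamma\dim\cW)$. By linearity and~\eqref{eq:decode}, the result is $\sum_tZ_t\odot Z'_t$.

\emph{Removing the safety assumption.} Take the codes of Lemma~\ref{lem:codes}. For a subset $T$ of these codes and a batch $t$ with label $(i,\vartheta,j)$, let $Z_{t,T}$ keep the sign vectors $a$ of $Z_t$ for which $(i,\vartheta,a)$ is safe for exactly the codes in $T$. Define $Z'_{t,T}$ in the same way using $-\vartheta$. Then
\[
\sum_tZ_t\odot Z'_t=\sum_{T,T'}\ \sum_tZ_{t,T}\odot Z'_{t,T'}.
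\]
If $T\cap T'=\emptyset$, then for every $t$ one of the two factors is zero, because every task is served. Otherwise, any code in $T\cap T'$ satisfies the safety assumption for the inner sum. There are only $\bigo(1)$ pairs $(T,T')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:param}]
By Lemma~\ref{lem:split}, a summand of~\eqref{eq:goal} equals
\[
SX_t\odot(S'Y_t+L'Y_t)\ +\ LX_t\odot S'Y_t\ +\ LX_t\odot L'Y_t.
\]
The vectors $SX_t$ and $S'Y_t$ have at most $sD$ nonzero entries in total. We list and sort them in $\tO(sD)$ time. The first two products are supported on these entries, so the queries of Lemma~\ref{lem:biased} evaluate them in $\tO(sDE)$ time. The same lemma lists the sign coordinates of $LX_t$ and $L'Y_t$, and Lemma~\ref{lem:pack} then sums the third products. Each of these costs is within~\eqref{eq:time}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:colored}]
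Put $\lambda=(\ln b)/h$. Then $\ln N=\lambda K$ and $\ln m=(\lambda-(\ln2)/h)K+\bigo(1)$. The first term of~\eqref{eq:time} is
\begin{equation}\label{eq:first}
\bigo\big(\sigma m\,e^{-(g-(\ln2)/h)K}\big).
\end{equation}

(i) Take
\[
B=10^4,\qquad\tau=0.36,\qquad w=1/16,\qquad\varphi=3/8,\qquad g=0.017.
\]
Then $\nu=0.65866\ldots$, $g_0=0.01767\ldots$ and $w\ln(2\nu)=0.01722\ldots$, so~\eqref{eq:g} holds. There are $h=1229$ primes up to $10^4$. Their sum is $5\,736\,396$, and $9895<\ln b<9896$. Thus, for large $m$,
\[
8.05\,K<\ln m\le\ln N<8.053\,K.
\]
We bound the four terms of~\eqref{eq:time} in order.
\begin{itemize}
\item We have $g-(\ln2)/1229>0.0164$ and $0.0164/8.053>0.00203$. So~\eqref{eq:first} is $\bigo(\sigma m^{0.99797})$.
\item The mean of the numbers $p_\ell+1$ is below $4669$. Maclaurin's inequality and the entropy bound for binomial coefficients give
\[
D\le\sum_{i\le0.36K}\binom Ki4669^i\le e^{(0.65342+0.36\ln4669)K}\le e^{3.695K}.
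\]
Also $\ln E=(\ln100-\ln\nu)K/16<0.314K$. So $E(D+E)\le2e^{4.009K}=\bigo(m^{0.4981})$.
\item The logarithm of the third term is at most $\big(0.017+\frac{11}{8}(8.053+\ln2)\big)K<12.044K$. This is less than $1.497\ln m$.
\item Finally, $2^{9K}<e^{6.24K}<m$.
\end{itemize}

(ii) Take a positive rational $\tau=\varphi\le\min\{\gamma,1\}/2$, put $w=\tau/2$, and fix $g$ as in~\eqref{eq:g}. None of these depends on $B$. As $B\to\infty$, we have $h\to\infty$ and, by the prime number theorem, $\lambda/\ln B\to1$. With $o(1)$ denoting quantities that tend to zero as $B$ grows,
\[
D\le2^K(B+1)^{\tau K}\le m^{\tau+o(1)},\qquad E\le2^KB^{\tau K/4}\le m^{\tau/4+o(1)}.
\]
The last two terms of~\eqref{eq:time} are at most $m^{1+\varphi+o(1)}$. Fix $B$ so large that the last three terms are $\bigo((s+m)m^\gamma)$ and that $(\ln2)/h\le g/2$. Then~\eqref{eq:first} is $\bigo(\sigma m^{1-\varepsilon})$ for $\varepsilon=g/(2\lambda)$.
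\end{proof}

\section{Pattern matching}\label{sec:pm}

We now prove Theorem~\ref{th:main}. First we remove the dependence on the number of colors, using Abrahamson's split into frequent and rare symbols.

\begin{lemma}\label{lem:balance}
A colored convolution with $s=\tO(m)$ and any number of colors can be solved in $\tO(m^{1.499})$ time. For every $\gamma>0$ there is $\varepsilon>0$ such that it can also be solved in $\tO(m^{1+\gamma}+\sqrt{s_xs_y}\,m^{1/2-\varepsilon})$ time.
\end{lemma}

\begin{proof}
Give the $\sigma$ colors with the most nonzero entries in $x_c$ to Theorem~\ref{th:colored}. Every other $x_c$ has at most $s_x/\sigma$ nonzero entries. So the other colors contain at most $s_xs_y/\sigma$ pairs of nonzero entries, which we multiply directly.

For the first bound, take $\sigma=\lceil m^{0.501}\rceil$. Part (i) then costs $\tO(m^{1.49897})$. For the second, let $2\varepsilon$ be the saving in part (ii), and take $\sigma=\lceil\sqrt{s_xs_y}\,m^{\varepsilon-1/2}\rceil$.
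\end{proof}

The next reduction is the standard dyadic decomposition. It plays the role of scaling in~\cite{GLU}.

\begin{lemma}\label{lem:reduce}
For a piecewise polynomial $\diamond$ and a text of length at most $2m$, $(+,\diamond)$ pattern matching reduces in $\tO(m)$ time to $\poly\log n$ colored convolutions of length $2m$. Each relevant entry of the pattern contributes $\tO(1)$ to $s_x$, and each relevant entry of the text contributes $\tO(1)$ to $s_y$.
\end{lemma}

\begin{proof}
By linearity it suffices to treat a score $x^uy^v\cdot\mathbf 1[Q(x,y)>0]$. Fix a relevant pattern entry $x$. The integers $y$ in the input range with $Q(x,y)>0$ form at most $\deg Q+1$ intervals. We find these in $\poly\log n$ time by Sturm sequences and bisection, and partition each into $\bigo(\log n)$ dyadic intervals.

The colors are the dyadic intervals $\Delta$ no longer than the input range. Set $x_\Delta[m-1-j]=\mathbf P[j]^u$ if $\Delta$ occurs in the partition for $\mathbf P[j]$. Set $y_\Delta[i]=\mathbf T[i]^v$ if $\mathbf T[i]\in\Delta$. All other entries, including those at ignore marks, are zero, and empty colors are omitted. An aligned pair shares exactly one color if $Q(\mathbf P[j],\mathbf T[i+j])>0$, and none otherwise. So entry $m-1+i$ of the colored convolution is $\mathbf O[i]$.
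\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Cut the text into $\bigo(n/m)$ overlapping pieces of length at most $2m$, starting at the multiples of $m$. By Lemmas~\ref{lem:reduce} and~\ref{lem:balance}, each piece takes $\tO(m^{1.499})$ time.

For \HamPM{}, rename the symbols of the pattern and the piece by sorting. Let $x_c$ and $y_c$ be the indicator vectors of symbol $c$ in the reversed pattern and in the piece. Their colored convolution counts the matches at every alignment. All numbers are now bounded by $\poly(m)$, so the frequent colors in Lemma~\ref{lem:balance} take $m^{1.49897}\poly\log m$ time. The rare colors give $\bigo(m^{1.499})$ pairs, each handled in constant time. The total is $\bigo(nm^{0.499})$.
\end{proof}

\section{Conclusion}\label{sec:concl}

Part (ii) of Theorem~\ref{th:colored} shows that the improvement is not confined to the balance point $\sqrt m$. Recall that the $k$-mismatch problem asks for all Hamming distances that are at most $k\le m$.

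\begin{corollary}\label{cor:tradeoffs}
For every $\gamma>0$ there is $\varepsilon>0$ such that the following bounds hold:
\begin{enumerate}
\item[(a)] $\tO(nm^\gamma+m^{-\varepsilon}n\sigma)$ for \HamPM{} over an alphabet of size $\sigma$;
\item[(b)] $\tO(nm^\gamma+m^{-\varepsilon}\sqrt{ns_ts_p})$ for every piecewise polynomial score, when the text and the pattern have $s_t$ and $s_p$ relevant entries;
\item[(c)] $\tO(nm^\gamma+nk/m^{1/2+\varepsilon})$ for the $k$-mismatch problem.
\end{enumerate}
\end{corollary}

\begin{proof}
Cut the text into pieces as before. For (a), apply Theorem~\ref{th:colored}(ii) to the indicator vectors.

For (b), let piece $i$ have $s_i$ relevant entries. By Lemmas~\ref{lem:reduce} and~\ref{lem:balance}, it takes $\tO(m^{1+\gamma}+\sqrt{s_is_p}\,m^{1/2-\varepsilon})$ time. Since $\sum_is_i\le2s_t$, the Cauchy--Schwarz inequality gives $\sum_i\sqrt{s_i}=\bigo(\sqrt{s_tn/m})$.

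For (c), we use the reduction of Gawrychowski and Uzna\'nski~\cite[Section~2]{GU}. In $\tO(m)$ time it either solves a piece, or reduces it to \HamPM{} on strings of length $\bigo(m)$ with $\bigo(k)$ runs of equal symbols. As they do, replace each indicator vector by its first difference. This leaves $\bigo(k)$ nonzero entries in total, so Lemma~\ref{lem:balance} takes $\tO(m^{1+\gamma}+km^{1/2-\varepsilon})$ time. Taking prefix sums twice recovers the match counts.
\end{proof}

Two more consequences follow from Theorem~\ref{th:main}. Matching an $m\times m$ template against an $n\times n$ image under a piecewise polynomial score takes $\tO(n^2m^{0.998})$ time, in place of $\tO(n^2m)$. To see this, cut the image into overlapping $2m\times2m$ tiles and flatten them by rows, padding the template with ignore marks. Also, by the equivalence proved in~\cite{CJVX}, for two sets of $n$ integers of polynomial size one can count the representations of each of $0,\dots,n-1$ as a sum of one element from each set in $\tO(n^{1.499})$ total time.

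We have not determined the true exponent of \HamPM{}, and we have no reason to think that $0.499$ is optimal. Nor do we improve the all-pairs half of the classification in~\cite{GLU}. There the best bound we know for $n$ vectors of dimension $n$ is $\bigo(n^{2.5886})$~\cite{UznR}, which still comes from balancing dense multiplication against enumeration. Our argument depends on the Fourier transform, and we leave open whether that balance can be beaten as well.

\end{document}
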